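\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Presym}{\mathsf{Pre}\textrm{-}\mathsf{Sym}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tHam}{\widetilde{\mathrm{Ham}}}

\begin{document}

\title[Pre-symplectic structures of corank two]{Pre-symplectic structures of corank two\\ on closed manifolds}
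\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which homotopy and cohomology classes on a closed manifold contain a closed two-form whose kernel is everywhere two-dimensional. The answer depends on the sign of an average Euler characteristic. When it is positive, we give a necessary and sufficient condition in all dimensions. When it is negative, we prove an existence theorem in dimension four under a genus inequality. It follows that a closed oriented four-manifold with indefinite intersection form and $b_2\ge 3$ carries a pre-symplectic structure of rank two as soon as it carries an oriented plane field. We also show that existence with prescribed invariants depends on the smooth structure.
\end{abstract}

\maketitle
\tableofcontents

\section*{\textsf{Introduction}}

Our subject is the existence of closed $2$-forms of constant rank on closed manifolds. Let $M$ be closed, connected and oriented, of dimension $2n+2\ge4$. A $2$-form $\eta$ on $M$ is a \emph{pre-symplectic structure of corank two} if
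\begin{itemize}
\item[i)] $d\eta=0$, and
\item[ii)] $\eta^n$ vanishes nowhere, while $\eta^{n+1}=0$.
\end{itemize}
The kernel of $\eta$ is then tangent to a transversely symplectic foliation by surfaces. For $n=1$ these are the transversely area-preserving foliations of $4$-manifolds.

Sch\"atz and Zambon \cite{SZ} construct charts for the set $\Presym^{2n}(M)$ of such forms around any one of its elements, using the Maurer--Cartan equation of their Koszul $L_\infty$-algebra. They show that this equation is obstructed already on the $4$-torus. We take up the global question which precedes theirs: is $\Presym^{2n}(M)$ non-empty, and which topological types does it contain?

Three neighbouring problems have classical answers.
\begin{itemize}
\item On open manifolds, the existence of transversely symplectic foliations reduces to homotopy theory, by work of Gromov and Haefliger \cite{Gromov,Haefliger}. See \cite{LaMe,FPT} for recent developments.
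\item In corank one there is an $h$-principle on closed manifolds, due to McDuff \cite{McDuff}.
\item If no transverse form is required, every field of $2$-planes on $M$ is homotopic to a foliation, by Thurston's theorem \cite{Thurston}.
\end{itemize}
The last two methods do not apply directly. Condition ii) is not open, and Thurston uses Reeb-type components whose holonomy does not preserve a transverse volume. The constructions on closed manifolds that we know of, such as fibrations, suspensions and locally homogeneous spaces \cite{BK,KM}, produce the manifold together with the form.

By \emph{formal data} we mean a pair $(\sigma,a)$, where $\sigma$ is a $2$-form of constant rank $2n$, not necessarily closed, and $a\in H^2(M;\RR)$. They are \emph{realizable} if some $\eta\in\Presym^{2n}(M)$ lies in the class $a$ and is homotopic to $\sigma$ through forms of rank $2n$. Clearly this requires $a^{n+1}=0$. The bundle $\nu=TM/\ker\sigma$ is symplectic, so $K=\ker\sigma$ is oriented, and we define the \emph{average Euler characteristic}
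$$\bar\chi(\sigma,a):=\langle e(K)\cup a^n,[M]\rangle .$$
A \emph{formal sphere leaf} is an embedded oriented $2$-sphere with trivial normal bundle on which $e(K)$, $c_1(\nu)$ and $a$ take the values $2$, $0$ and $0$. In dimension at least six, a class in $\pi_2(M)$ with these three values suffices (Remark \ref{rem:pi2}).

\begin{thmA}
Formal data with $a^{n+1}=0$ which admit a formal sphere leaf are realizable. For formal data with $\bar\chi(\sigma,a)>0$ this criterion is complete:
$$\boxed{(\sigma,a)\text{ is realizable}\iff a^{n+1}=0\text{ and there is a formal sphere leaf.}}$$
\end{thmA}

The necessity of the sphere is a direct consequence of a theorem of Connes \cite{Connes}. The new part is the existence statement. When $\bar\chi$ is negative, a surface of small enough genus can replace the sphere.

\begin{thmB}
Let $(\sigma,a)$ be formal data on a $4$-manifold, with $a^2=0$. Let $\Sigma\subset M$ be a closed connected oriented surface such that
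$$\Sigma\cdot\Sigma=e(\nu)\cdot\Sigma=a\cdot\Sigma=0,\qquad e(K)\cdot\Sigma<\min\{\chi(\Sigma),0\}.$$
Then $(\sigma,a+\lambda\,\PD[\Sigma])$ is realizable for all large $\lambda$. In particular $(\sigma,\PD[\Sigma])$ is realizable.
\end{thmB}

This settles the existence question for most $4$-manifolds.

\begin{corC}
Let $M$ be a closed connected oriented $4$-manifold with indefinite intersection form and $b_2\ge3$. The following are equivalent:
\begin{enumerate}
\item $M$ carries a pre-symplectic structure of rank two;
\item $M$ carries an oriented plane field;
\item $b^+-b_1$ and $b^--b_1$ are odd.
\end{enumerate}
If they hold, every non-zero rational class of square zero contains such a structure. In particular, a closed simply connected $4$-manifold with $b_2\ne2$ carries a pre-symplectic structure of rank two if, and only if, $b^+$ and $b^-$ are odd.
\end{corC}

In contrast with the theorems of McDuff and Thurston, the finer question cannot be answered by homotopy theory.

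\begin{corD}
There are two homeomorphic closed $4$-manifolds, and a triple of classes $(a,e(K),e(\nu))$ coming from formal data on both, which is realized by a pre-symplectic structure on the first manifold but not on the second.
\end{corD}

The existence proofs have three steps.
\begin{itemize}
\item[i)] Any formal data can be represented by a closed form which is pre-symplectic outside a single \emph{hole} $D^2\times U$, where it is the coupling form of a Hamiltonian connection.
\item[ii)] The Calabi invariant of the holonomy around the hole is a multiple of $a^{n+1}$. If it vanishes, Banyaga's theorem makes the holonomy a product of commutators. The connection could then be made flat if $D^2$ were a surface of large genus.
\item[iii)] We give the leaves through the hole as many handles as needed, without changing the manifold or the formal data. Only this step uses the sphere of Theorem A or the surface of Theorem B.
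\end{itemize}
Reducing an existence problem to holes, and filling them by means of the algebra of diffeomorphism groups, is Thurston's idea \cite{Thurston}. Kotschick and Morita \cite{KM} absorb commutators in extra handles to construct flat area-preserving surface bundles; there the handles change the manifold. Step iii) uses plugs in the spirit of Wilson \cite{Wilson} and, for Theorem B, a version of the inflation of Lalonde and McDuff \cite{LM}.

We leave two questions open.
\begin{itemize}
\item \emph{The negative range.} For $\bar\chi<0$ we give sufficient conditions only. We do not know whether realizability forces an adjunction inequality on $4$-manifolds.
\item \emph{The borderline.} We have no existence theorem for $\bar\chi=0$ in the absence of a formal sphere leaf. This includes all $4$-manifolds with definite intersection form.
\end{itemize}

\medskip
\noindent\textbf{Structure of the paper:}
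Section \ref{sec:setup} introduces boxes and holes. Section \ref{sec:hole} carries out step i). Section \ref{sec:fill} contains steps ii) and iii), and proves the existence statements of Theorems A and B. Section \ref{sec:four} deduces Corollary C and gives examples. Section \ref{sec:obs} treats the obstruction and proves Corollary D. The appendix recalls convex integration.

\medskip
\noindent\textbf{Convention:}
Everything is smooth, and corners are rounded tacitly. We write $D$ for the closed $2$-disc and $I=[0,1]$. A \emph{symplectic ball} is a compact $2n$-dimensional symplectic manifold diffeomorphic to a closed ball. ``Near $P$'' means ``on some neighbourhood of $P$''. Homotopies of forms of rank $2n$ are always through forms of rank $2n$.

\section{\textsf{Formal data, boxes and holes}}\label{sec:setup}

\subsection{Formal data near a two-complex}

The space of skew-symmetric forms of rank $2n$ on $\RR^{2n+2}$ is homotopy equivalent to $SO(2n+2)/(SO(2)\times U(n))$. It is simply connected, and $(e(K),c_1(\nu))$ identifies its second homotopy group with a subgroup of index two in $\ZZ^2$.

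\begin{lemma}\label{lem:germ}
Let $P\subset M$ be a finite $2$-complex with $H^2(P;\ZZ)$ free, and let $\eta$ be an exact form of rank $2n$ defined near $P$. Suppose that $a|_P=0$, and that $\eta$ and $\sigma$ have the same classes $e(K)$ and $c_1(\nu)$ on $P$. Then, after a homotopy of $\sigma$, there is a closed form $\zeta$ in the class $a$ with $\sigma=\zeta=\eta$ near $P$.
\end{lemma}

\begin{proof}
The only obstruction to a homotopy from $\sigma$ to $\eta$ over $P$ lies in $H^2(P;\pi_2)$. This group injects into $H^2(P;\ZZ^2)$, where the obstruction becomes the difference of the characteristic classes. So the homotopy exists, and it extends to $M$. Any closed form in the class $a$ differs from $\eta$ near $P$ by an exact form $d\beta$. Subtract the differential of a cut-off of $\beta$.
\end{proof}

\begin{remark}\label{rem:pi2}
For $n\ge2$, every class in $\pi_2(M)$ is represented by an embedded sphere. Its normal bundle has rank at least four, so it is trivial exactly when $w_2(M)\equiv e(K)+c_1(\nu)$ vanishes on the sphere. Hence any class on which $(e(K),c_1(\nu),a)$ takes the values $(2,0,0)$ contains a formal sphere leaf.
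\end{remark}

\subsection{Boxes and holes}

Let $S$ be a compact oriented surface and $(U,\omega)$ a compact symplectic $2n$-manifold with boundary. A \emph{connection form} is an element $\alpha\in\Omega^1(S;\mathcal C^\infty(U))$ which vanishes near $S\times\partial U$. We regard it as a $1$-form on $S\times U$. The closed form $\omega+d\alpha$ defines a Hamiltonian connection, whose horizontal planes are orthogonal to the fibres $U$. Its \emph{curvature} $F\in\Omega^2(S;\mathcal C^\infty(U))$ is determined by
$$(\omega+d\alpha)^{n+1}=(n+1)\,F\wedge\omega^n .$$
The form $\omega+d\alpha-F$ has rank $2n$. We call $\alpha$ \emph{flat} where $F=0$.

\begin{definition}
A \emph{box} for a closed $2$-form $\eta$ is an orientation preserving embedding $S\times U\to M$ on which $\eta=\omega+d\alpha$, for a connection form $\alpha$ which is flat near $\partial S\times U$. It is \emph{trivial} if $\alpha=0$. A \emph{hole} is a box in which $S=D$ and $U$ is a symplectic ball.

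If $\eta$ has rank $2n$ outside finitely many disjoint boxes, we write $\eta^\flat$ for the form of rank $2n$ obtained by subtracting their curvatures.
\end{definition}

\begin{remark}\label{rem:change}
Changing $\alpha$ away from $\partial S$ changes neither the cohomology class of $\eta$ nor the homotopy class of $\eta^\flat$, since connection forms can be interpolated linearly.
\end{remark}

Boxes can be joined in the transverse direction. Suppose that $\eta$ has rank $2n$ on an open set. There its kernel defines a foliation, whose \emph{plaques} are discs in leaves.

\begin{lemma}\label{lem:join}
Let $D\times U_1$ and $D\times U_2$ be disjoint boxes, and $u_i\in\partial U_i$. Take an arc from $(0,u_1)$ to $(0,u_2)$ which runs outside the boxes, in the region where $\eta$ has rank $2n$. Then the two boxes are contained in a box $D\times(U_1\natural U_2)$ which is trivial over the neck of the boundary connected sum. The added part lies in an arbitrarily small neighbourhood of the union of the arc and the two plaques $D\times\{u_i\}$.
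\end{lemma}

\begin{proof}
Since $D$ is simply connected, each box extends a little beyond $u_i$ as a trivial box. We may assume that the arc leaves the boxes through the centres of the added plaques. The foliation has codimension at least two, so after a small perturbation the arc is nowhere tangent to it. A neighbourhood of the arc is then a trivial box $D\times V$ with small plaques, where $V$ is a thickened arc. Near its two ends, these small plaques lie inside the plaques just added. We interpolate between the small and the large plaques, using that orientation preserving embeddings of $D$ in a disc are isotopic.
\end{proof}

Whenever we use this lemma, the arc has to avoid a set built from regular neighbourhoods of complexes of dimension at most two, and from necks constructed before. As $\dim M\ge4$, the complement of such a set is connected, so the arc exists.

\section{\textsf{Reduction to a single hole}}\label{sec:hole}

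\subsection{The reduction}\label{subsec:red}

The following result needs no assumption on the formal data.

\begin{proposition}\label{prop:hole}
Let $\sigma$ have rank $2n$ and let $\zeta$ be closed. Suppose that $\sigma=\zeta$ near $P$, where $P$ is a compact regular neighbourhood of a complex of dimension at most two. Then there is a closed form $\eta$ such that:
\begin{enumerate}
\item $[\eta]=[\zeta]$, and $\eta=\zeta$ near $P$;
\item $\eta$ has rank $2n$ outside one hole, which is disjoint from $P$;
\item $\eta^\flat$ is homotopic to $\sigma$.
\end{enumerate}
\end{proposition}

We prove it one ball at a time. Let us say that a pair $(\sigma,\zeta)$, with $\sigma$ of rank $2n$ and $\zeta$ closed, is \emph{solved} on a compact set $P$ if there are finitely many disjoint holes for $\zeta$ inside $P$ such that, near $P$, the form $\zeta$ has rank $2n$ outside these holes and $\sigma=\zeta^\flat$.

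\begin{lemma}\label{lem:step}
Let $(\sigma,\zeta)$ be solved on a compact set $P$, and let $C\subset M$ be a closed ball. We can change $\sigma$ by a homotopy and $\zeta$ by an exact form, both away from $P$, so that the pair becomes solved on a compact set containing $P\cup C$. The new holes are disjoint from $P$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hole}]
Cover $M$ by finitely many balls and apply Lemma \ref{lem:step} to each in turn. This gives the statement with finitely many holes. Lemma \ref{lem:join} merges them into one, since a boundary connected sum of symplectic balls is a symplectic ball. If no hole has appeared, we take any small trivial one.
\end{proof}

\subsection{Proofs for Section \ref{subsec:red}}

We need an elementary fact about flows. A \emph{flow box} for a vector field $V$ is an embedded product of a compact interval and a compact cube, with coordinates $(s,y)$ in which $V=\partial_s$.

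\begin{lemma}\label{lem:flow}
Let $V$ be a nowhere vanishing vector field on a manifold, and let $g$ be a function with compact support.
\begin{enumerate}
\item There are finitely many arbitrarily small flow boxes $I_i\times\Delta_i$ whose interiors cover the support of $g$, and interior points $s_i^+,s_i^-\in I_i$, such that all the discs $\Delta_i^\pm=\{s_i^\pm\}\times\Delta_i$ are pairwise disjoint. If $t$ is a submersion with $V(t)=0$, we can use $t$ as one of the coordinates on each $\Delta_i$.
\item Given neighbourhoods of these discs, there are compactly supported functions $h^+,h^-$ with
$$g+V(h^\pm)=\sum_i g_i^\pm ,$$
where $g_i^\pm$ is supported in the interior of the $i$-th box and in the given neighbourhood of $\Delta_i^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with any finite cover by small flow boxes and treat them one after the other. Let $J\times\Delta$ be the next box. For $y\in\Delta$, the segment $J\times\{y\}$ meets the discs chosen so far in finitely many points. So there are a subinterval $J_y$ and a small cube $\Delta_y$ centred at $y$ such that $J_y\times\Delta_y$ misses those discs. The interiors of finitely many $\Delta_y$ cover $\Delta$. Replace $J\times\Delta$ by the corresponding boxes $J\times\Delta_y$, and choose pairwise distinct levels $s_y^\pm$ in the interiors of the $J_y$.

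(2) By a partition of unity we may assume that $g$ is supported in the interior of one box. Choose a bump function $b(s)$ of integral one, concentrated at $s_i^\pm$, and put $g_i^\pm=b(s)\int g(s',y)\,ds'$. Then integrate $g_i^\pm-g$ in $s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Let $O$ be an open ball containing $C$, and let $C_1\subset O$ be a compact neighbourhood of $C$. Let $P_1$ be a compact neighbourhood of $P$ near which $\sigma=\zeta^\flat$. All changes will have compact support in $O\setminus P$ and will vanish near $P_1$. The bundle $\ker\sigma$ is trivial over $O$, so it has a nowhere vanishing section $V$ there. Apply Lemma \ref{lem:flow} (1) to $V$ on $O\setminus P$ and to a function which equals $1$ on $C_1\setminus\Int P_1$. We obtain disjoint transverse discs $\Delta_i^+$.

\smallskip
\noindent\emph{Step 1: we arrange $\sigma=\zeta$ near each $\Delta_i^+$, keeping $\iota_V\sigma=0$.}
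Let $\Delta$ be a slightly larger open transverse disc. The restriction $\sigma|_\Delta$ has rank $2n$. By Corollary \ref{cor:ample}, it is homotopic to a closed form $\zeta|_\Delta+d\beta$, where $\beta$ and the homotopy are trivial near $P_1\cap\Delta$.

Consider a thin flow box $(-\varepsilon,\varepsilon)\times\Delta$, with projection $\pi$ to $\Delta$. On it,
$$\zeta-\pi^*(\zeta|_\Delta)=d\gamma,\qquad \gamma=\int_0^s\iota_V\zeta\,ds'.$$
Choose a cut-off function supported in this box and equal to $1$ near $\Delta_i^+$. We add to $\zeta$ the differential of the product of this function with $\pi^*\beta-\gamma$. Near $\Delta_i^+$ the result is $\pi^*(\zeta|_\Delta+d\beta)$.

On the same box, $\sigma$ is a family $\sigma_s$ of forms of rank $2n$ on $\Delta$. We deform $\sigma_s$ to $\sigma_0$, and then to $\zeta|_\Delta+d\beta$. At each point we run this homotopy for the time given by the cut-off function. The field $V$ stays in the kernel.

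If $\varepsilon$ is small, every segment $(-\varepsilon,\varepsilon)\times\{y\}$ which meets both $P_1$ and the support of the cut-off lies in the open set where $\sigma=\zeta$. Moreover $\beta$ and the homotopy are trivial near $y$. So nothing changes near $P_1$.

\smallskip
\noindent\emph{Step 2: convex integration.}
Let $E$ be the union of $P_1$ with compact neighbourhoods of the discs $\Delta_i^+$, chosen so that $\sigma=\zeta$ near $E$ in $O\setminus P$. By Lemma \ref{lem:flow} (2), there is a function $t$ with $V(t)=1$ on $C_1\setminus\Int E$. Let $W\subset O\setminus P$ be the open set where $V(t)>0$.

Call a $2$-form on $W$ \emph{admissible} if it has rank $2n$ on the level sets of $t$. The form $\sigma$ is admissible, because $\iota_V(\sigma^n\wedge dt)=V(t)\,\sigma^n$. Corollary \ref{cor:ample} gives an admissible form $\eta=\zeta+d\beta_1$ on $W$, homotopic to $\sigma$ through admissible forms. Both $\beta_1$ and the homotopy are trivial near $E\cap W$.

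\smallskip
\noindent\emph{Step 3: moving $\eta^{n+1}$ into slabs.}
Fix a volume form on $W$, and define a function $g$ and a vector field $R$ by
$$\eta^{n+1}=g\,\vol,\qquad \iota_R\vol=(n+1)\,dt\wedge\eta^n .$$
The field $R$ is nowhere zero and spans the kernel of $\eta$ on each level set of $t$. For any function $h$, the closed form $\eta+dh\wedge dt$ agrees with $\eta$ on the level sets, and
\begin{equation}\label{eq:linear}
(\eta+dh\wedge dt)^{n+1}=(g+R(h))\,\vol .
\end{equation}

Let $\rho\colon W\to[0,1]$ have compact support and equal $1$ near $C_1\setminus\Int E$. Since $g$ vanishes near $E\cap W$, the function $\rho g$ has compact support in $W\setminus E$, and $(1-\rho)g=0$ on $C_1\cap W$. Apply Lemma \ref{lem:flow} to $R$ and $\rho g$ on $W\setminus E$, with flow boxes so small that those meeting $C$ lie in $\Int C_1$. Thickening the discs in the direction of $R$, we get pairwise disjoint \emph{slabs}
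$$Q_i^\pm=I_i^\pm\times J_i\times B_i,$$
with coordinates $(s,t,y)$, where $B_i$ is a $2n$-cube and $R=\partial_s$. We also get functions $h^\pm$ such that
$$g+R(h^\pm)=(1-\rho)g+\sum_i g_i^\pm,$$
with $g_i^\pm$ supported in the interior of $Q_i^\pm$.

\smallskip
\noindent\emph{Step 4: cutting the slabs into holes.}
Given $\delta>0$, choose functions $\kappa^\pm\colon\RR\to[0,1]$ with $\kappa^++\kappa^-=1$. We require each of them to be supported in the interior of a union of pairwise disjoint closed intervals of length $\delta$. Set
$$\eta'=\eta+d\big(\kappa^+(t)h^++\kappa^-(t)h^-\big)\wedge dt=\eta+\sum_\pm\kappa^\pm(t)\,dh^\pm\wedge dt .$$
The second expression shows that $\eta'-\eta$ is bounded independently of $\delta$. By \eqref{eq:linear},
$$\eta'^{\,n+1}=\Big((1-\rho)g+\sum_{i,\pm}\kappa^\pm(t)\,g_i^\pm\Big)\vol .$$

Consider a slab $Q_i^\pm$ which meets $C$. Choose a closed ball $U\subset\Int B_i$ whose interior contains the projection of the support of $g_i^\pm$. Let $J$ be one of the intervals belonging to $\kappa^\pm$ on which $\kappa^\pm g_i^\pm$ is not identically zero. For small $\delta$ we have $J\subset J_i$.

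The fibres of $(s,t)$ are symplectic for $\eta'$. So on the face $s=\min I_i^\pm$ the kernel of $\eta'$ is spanned by a field $\partial_t+Y$, with $Y$ tangent to $B_i$ and bounded independently of $\delta$. Start from the copy of $U$ in the fibre over $(\min I_i^\pm,\min J)$. Move it first along $\partial_t+Y$ and then along $\partial_s$. For small $\delta$, this defines an embedding
$$\Psi\colon I_i^\pm\times J\times U\to Q_i^\pm ,$$
and the interior of its image contains the part of the support of $\kappa^\pm g_i^\pm$ lying over $J$.

Both flows preserve the symplectic forms of the fibres. Hence $\Psi^*\eta'$ restricts on each level of $t$ to one and the same symplectic form $\omega$ on $U$. As it is closed, we can write
$$\Psi^*\eta'=\omega+dH\wedge dt .$$
On the face $s=\min I_i^\pm$ the field $\partial_t$ is in the kernel, so we can normalize $H=0$ there. The curvature is $\partial_sH\,ds\wedge dt$, and it has compact support in the interior. Therefore $H$ vanishes near $\partial U$, and $\Psi$ is a hole with connection form $H\,dt$.

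The holes obtained from all slabs meeting $C$ are pairwise disjoint and lie in $\Int C_1$. Let $P'$ be the union of $P$, $C$ and these holes. Near $P'\cap W$, the form $\eta'$ has rank $2n$ outside the holes.

\smallskip
\noindent\emph{Step 5: cutting off.}
We have $\eta'=\zeta+d\beta'$ on $W$, with $\beta'=0$ near $E\cap W$. Replace $\zeta$ by $\zeta+d(\rho\beta')$. This form equals $\eta'$ on $C_1\cap W$ and is unchanged near $E$.

Let $F$ be the sum of the curvatures of the new holes; it is divisible by $dt$. Follow the homotopy of Step 2 by the linear paths from $\eta$ to $\eta'$ and from $\eta'$ to $\eta'-F$. This is a path of admissible forms, constant near $E\cap W$.

We project it to forms of rank $2n$. For an admissible form $\phi$, put $\theta=*(\phi^n\wedge dt)$, using a fixed metric. There is a unique function $f$ with $(\phi-f\,\theta\wedge dt)^{n+1}=0$. The form $\phi-f\,\theta\wedge dt$ is again admissible, so it has rank $2n$, and $f=0$ wherever $\phi$ already has rank $2n$. The projected path starts at $\sigma$, and its end point equals $\eta'-F$ near $P'\cap W$. Running it for time $\rho$ gives the required homotopy of $\sigma$. The new pair is solved on $P'$.
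\end{proof}

\section{\textsf{Filling the hole}}\label{sec:fill}

\subsection{Commutators}

For a symplectic ball $U$, let $\tHam(U)$ be the universal cover of the group of compactly supported Hamiltonian diffeomorphisms of $\Int U$. The Calabi homomorphism sends the path generated by $H_\vartheta$ to $\int\!\int_U H_\vartheta\,\omega^n\,d\vartheta$. We use the following result.

\begin{theorem}[Banyaga \cite{Banyaga}]\label{thm:Banyaga}
The kernel of the Calabi homomorphism on $\tHam(U)$ is a perfect group.
\end{theorem}

\begin{lemma}\label{lem:comm}
Let $\alpha$ be a connection form on $D\times U$, flat near $\partial D\times U$, with $\int_{D\times U}(\omega+d\alpha)^{n+1}=0$. There is $N\ge1$ with the following property. For every compact connected oriented surface $S$ of genus at least $N$ with $\partial S=\partial D$, the germ of $\alpha$ along the boundary extends to a flat connection form on $S\times U$.
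\end{lemma}

\begin{proof}
By Stokes' theorem, the integral equals $(n+1)\int_{\partial D\times U}\alpha\wedge\omega^n$. So the holonomy $\varphi\in\tHam(U)$ along $\partial D$ has Calabi invariant zero. By Theorem \ref{thm:Banyaga} it is a product of $N$ commutators, for some $N$.

The surface $S$ retracts onto a bouquet of circles, and $\partial S$ is the standard product of commutators in these circles. Pulling back a connection from the bouquet, we get a flat connection form on $S\times U$ with boundary holonomy $\varphi$. Near $\partial S$ it differs from $\alpha$ by a Hamiltonian gauge transformation. The two holonomies agree in the universal cover, so this gauge transformation is null-homotopic and extends over $S$. Applying the extension gives the required form.
\end{proof}

\subsection{Reconnecting the leaves}

The next lemma concerns corank one. We will use its product with a circle, which changes the way in which leaves are glued across a family of annuli.

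\begin{lemma}\label{lem:plug}
Let $(W,\omega)$ be a connected symplectic $2n$-manifold without boundary. Let $U'$ be a disjoint union of symplectic balls, and let $j_0,j_1\colon U'\to W$ be symplectic embeddings which extend symplectically to slightly larger balls. There are a $1$-form $\beta$ with compact support in $(0,1)\times W$ and an embedding $k\colon I\times U'\to I\times W$ such that:
\begin{enumerate}
\item $\omega+d\beta$ has rank $2n$, and is homotopic to $\omega$ by a homotopy with compact support in $(0,1)\times W$;
\item $k^*(\omega+d\beta)$ is the pullback of the symplectic form of $U'$;
\item $k=\id\times j_0$ near $\{0\}\times U'$, and $k=\id\times j_1$ near $\{1\}\times U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the larger balls. By the disc theorem there is a smooth, not necessarily symplectic, isotopy $j_r$ from $j_0$ to $j_1$, constant near the ends. Put $k(r,u)=(r,j_r(u))$. On the image of $k$, let $\omega'$ be the push-forward of the symplectic form of $U'$. It is closed, has rank $2n$, and equals $\omega$ near the ends of the tubes.

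Relative to its ends, each tube is a thickened $1$-cell. Hence $\omega'-\omega$ has a primitive which vanishes near the ends. Moreover $\omega$ is homotopic to $\omega'$ relative to the ends, because the space of forms of rank $2n$ on $\RR^{2n+1}$ is homotopy equivalent to the simply connected space $SO(2n+1)/U(n)$.

Cut off the primitive and the homotopy between the smaller and the larger tubes. We get a closed form and a form of rank $2n$ on $I\times W$. Both equal $\omega'$ near the smaller tubes, and both equal $\omega$ outside a compact subset of $(0,1)\times W$. Now apply Corollary \ref{cor:ample}, relative to the smaller tubes and to the complement of a slightly larger relatively compact open set.
\end{proof}

\subsection{Handles from a sphere}\label{subsec:sphere}

\begin{proof}[Proof of the existence statement in Theorem A]
Let $\Sigma$ be a formal sphere leaf. Identify a neighbourhood of it with $\Sigma\times\RR^{2n}$, preserving orientations. The pullback of the standard symplectic form is exact, and its classes $e(K)$ and $c_1(\nu)$ take the values $2$ and $0$ on $\Sigma$. By Lemma \ref{lem:germ} and Proposition \ref{prop:hole}, there is a closed form $\eta$ in the class $a$ such that:
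\begin{itemize}
\item $\eta$ has a trivial box $\Sigma\times U_0$, with $U_0$ a small ball;
\item $\eta$ has rank $2n$ outside one hole $D\times U$, disjoint from this box;
\item $\eta^\flat$ is homotopic to $\sigma$.
\end{itemize}
Let $\alpha$ be the connection form of the hole. Choose a ball $U'\subset\Int U$ such that $\alpha$ is supported in $D\times\Int U'$. We have
$$\int_{D\times U'}\eta^{n+1}=\langle a^{n+1},[M]\rangle=0 .$$
Let $N$ be the number given by Lemma \ref{lem:comm} for $D\times U'$.

Choose $2N$ disjoint discs $D_1^\pm,\dots,D_N^\pm$ in the interior of $D$. By Remark \ref{rem:change} we may assume that $\alpha$ vanishes near them, so that each $D_i^\pm\times U$ is a trivial box.

Write $\Sigma=D^-\cup D^+$ as the union of two discs which overlap in a belt $S^1\times I$, with $\partial D^-=S^1\times\{0\}$ and $\partial D^+=S^1\times\{1\}$. The belt is a collar of both discs. Using Lemma \ref{lem:join}, join every box $D_i^-\times U$ to $D^-\times U_0$, and every box $D_i^+\times U$ to $D^+\times U_0$. We take the necks disjoint, outside the hole and $\Sigma\times U_0$, and attached at distinct points of $\partial U_0$.

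The collars of all the plaques of the joined boxes now form an embedded product
$$S^1\times I\times W,\qquad W=U_0\,\natural\,U_1^-\,\natural\cdots\natural\,U_N^-\,\natural\,U_1^+\,\natural\cdots\natural\,U_N^+ ,$$
on which $\eta$ is the pullback of a symplectic form on $W$. Each $U_i^\pm$ is a copy of $U$, and
$$S^1\times\{0\}\times U_i^-=\partial D_i^-\times U,\qquad S^1\times\{1\}\times U_i^+=\partial D_i^+\times U .$$

Apply Lemma \ref{lem:plug} to $\Int W$ and $N$ copies of $U'$. Here $j_0$ sends the $i$-th copy into $U_i^-$, and $j_1$ sends it into $U_i^+$, both by the inclusion $U'\subset U$. Add the pullback of $d\beta$ to $\eta$ on $S^1\times I\times W$. By part (1) of the lemma, the new form has rank $2n$ there, and the cohomology class of $\eta$ and the homotopy class of $\eta^\flat$ are unchanged.

By parts (2) and (3), the map $\id_{S^1}\times k$ provides $N$ trivial boxes $S^1\times I\times U'$. The $i$-th one joins $\partial D_i^-\times U'$ to $\partial D_i^+\times U'$. Together with the part of $D\times U'$ lying outside the discs $D_i^\pm$, they form a box $S\times U'$. The surface $S$ is obtained from $D$ by attaching $N$ handles, and it is oriented by the kernel of $\eta^\flat$. The connection form is $\alpha$, extended by zero, and $\eta$ has rank $2n$ outside this box.

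By Lemma \ref{lem:comm}, we can replace $\alpha$ by a flat connection form with the same germ along $\partial S$. The resulting form is pre-symplectic on all of $M$. It realizes $(\sigma,a)$ by Remark \ref{rem:change}.
\end{proof}

\subsection{Handles from a surface}

We now take $n=1$. The proof of Theorem B follows the same lines, but the handles are borrowed from a family of closed leaves, whose transverse area we are free to increase.

\begin{proof}[Proof of Theorem B]
The number $e(K)\cdot\Sigma$ is even, since it is congruent to $\Sigma\cdot\Sigma-e(\nu)\cdot\Sigma$ modulo $2$. After adding trivial handles to $\Sigma$, we may therefore assume that
$$\chi(\Sigma)=e(K)\cdot\Sigma+2\le0 .$$
In particular $\Sigma$ has genus at least one.

\smallskip
\noindent\emph{Step 1: a local model.}
Identify a neighbourhood of $\Sigma$ with $\Sigma\times\RR_z\times\RR_w$, preserving orientations. Choose polar coordinates $(\varrho,\vartheta)$, with $\varrho<4$, on a disc in $\Sigma$. In the slice $w=0$, let $P_0$ be the union of three surfaces:
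\begin{itemize}
\item the surface $\Sigma_1$ obtained from $\Sigma\times\{0\}$ by adding one trivial handle inside $\{\varrho<1,\ 0\le z<1\}$;
\item the cylinder $Z$ obtained by rotating a curve of the $(\varrho,z)$-plane which goes straight down from $(3,0)$ to $(3,-2)$, makes a half turn below $z=-2$, and goes straight up from $(2,-2)$ to $(2,-1)$;
\item the disc $D_*=\{\varrho\le2,\ z=-1\}$.
\end{itemize}
Let $\ell$ be the length of the curve. We define a submersion $f$ near $P_0$ in $\Sigma\times\RR_z$ as follows. Near $\Sigma_1$ it is the signed distance to $\Sigma_1$, positive on the upper side. Near $Z$ it is minus the arc length parameter of the nearest point on the slightly prolonged curve. Near $D_*$ it is $-\ell-1-z$. These definitions agree on the overlaps.

Our model is the exact form $df\wedge dw$. It has $\Sigma_1$ as a closed leaf and $D_*$ as a plaque. Near $Z$, its leaves are annuli swept out by normal segments to the curve.

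The complex $P_0$ is homotopy equivalent to $\Sigma\vee T^2$. Its second homology is generated by $\Sigma_1$ and by the torus
$$T=(\Sigma_1\cap\{\varrho\le3\})\cup Z\cup D_* ,$$
which lies in a ball of $M$. Thus $a|_{P_0}=0$, and the Euler classes of $\sigma$ vanish on $T$.

For the model, $\nu$ is trivial and $e(K)\cdot\Sigma_1=\chi(\Sigma_1)=\chi(\Sigma)-2$. These are the values for $\sigma$. To compute $e(K)\cdot T$ for the model, take the section $\partial_\vartheta$ of $K$ along $Z$ and extend it over the other two pieces of $T$, which lie in leaves. On both of them, the gradient of $f$ is the outward normal of $T$: it points up along $\Sigma_1$ and down along $D_*$. So the orientations of $K$ and $T$ agree on both, and
$$e(K)\cdot T=\chi(\Sigma_1\cap\{\varrho\le3\})+\chi(D_*)=-1+1=0 .$$

Hence Lemma \ref{lem:germ} applies. By Proposition \ref{prop:hole}, there is a closed form $\eta$ in the class $a$ which equals the model near $P_0$ and has rank $2$ outside one hole $D\times U$, disjoint from $P_0$. Moreover $\eta^\flat$ is homotopic to $\sigma$. Choose $U'\subset U$ and $N$ as in Section \ref{subsec:sphere}, using $a^2=0$.

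\smallskip
\noindent\emph{Step 2: a family of annuli.}
The model contains trivial boxes $\Sigma_1\times U_0$ and $D_*\times U_*$, where $U_0$ and $U_*$ are small discs in the $(f,w)$-plane. The annuli along $Z$ form a product $S^1\times I\times(U_0\natural U_*)$. We orient $I$ so that $\varrho$ increases along it over $U_0$. Because of the half turn, $\varrho$ decreases along it over $U_*$. After enlarging $D_*$ slightly, we therefore have
$$S^1\times\{0\}\times U_*=\partial D_*\times U_*,\qquad S^1\times\{1\}\times U_0=\partial\Sigma'\times U_0 .$$
Here $\Sigma'\subset\Sigma_1$ is the part beyond the annulus. It has one boundary circle and the same genus as $\Sigma$.

Choose disjoint discs $D_1,\dots,D_N\subset\Int D$, and make $\alpha$ vanish near them. Join the boxes $D_i\times U$ to $D_*\times U_*$ by Lemma \ref{lem:join}, avoiding the hole and the rest of the model. The family of annuli extends to a product
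$$S^1\times I\times W,\qquad W=U_0\,\natural\,U_*\,\natural\,U_1\,\natural\cdots\natural\,U_N,$$
where each $U_i$ is a copy of $U$ and $S^1\times\{0\}\times U_i=\partial D_i\times U$.

\smallskip
\noindent\emph{Step 3: inflation and filling.}
Let $\tau$ be a non-negative $2$-form of integral one with compact support in $\Int U_0$. Add $\lambda\tau$ to $\eta$ on $\Sigma_1\times U_0$, where $\lambda\ge0$. The rank does not change, the homotopy class of $\eta^\flat$ does not change, and the cohomology class becomes $a+\lambda\,\PD[\Sigma]$. The hole is untouched, so $U$, $U'$ and $N$ do not depend on $\lambda$.

For large $\lambda$, the interior of $U_0$ contains $N$ disjoint discs of the same area as $U$. By Moser's theorem they are symplectomorphic to $U$. Apply Lemma \ref{lem:plug} to $N$ copies of $U'$, where $j_0$ sends the $i$-th copy into $U_i$ and $j_1$ sends it into the $i$-th of these discs.

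As in Section \ref{subsec:sphere}, we obtain a box $S\times U'$ outside which the form has rank $2$. This time $S$ is obtained from $D$ by replacing each $D_i$ with a cylinder followed by a copy of $\Sigma'$. So $S$ has genus at least $N$, and Lemma \ref{lem:comm} finishes the construction.

For the last assertion of the theorem, take $a=0$ and divide the form by $\lambda$.
\end{proof}

\section{\textsf{Four-manifolds and examples}}\label{sec:four}

\subsection{Plane fields with prescribed Euler numbers}

On an oriented $4$-manifold, homotopy classes of forms of rank two correspond to homotopy classes of oriented plane fields, and $c_1(\nu)=e(\nu)$. Let $L=H^2(M;\ZZ)/\text{torsion}$, and put
$$m_\pm=3\,\mathrm{sign}(M)\pm2\chi(M).$$
We recall the theorem of Hirzebruch and Hopf \cite{HH}: two elements $c_+,c_-\in L$ are of the form $c_\pm=e(K)\pm e(\nu)$, for some oriented plane field $K$, if and only if they are characteristic and $c_\pm^2=m_\pm$.

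Every characteristic element satisfies $c^2\equiv\mathrm{sign}(M)\pmod 8$, see \cite{Serre}. Since $\chi(M)\pm\mathrm{sign}(M)=2(1-b_1+b^\pm)$, the congruences $m_\pm\equiv\mathrm{sign}(M)\pmod8$ hold exactly when $b^+-b_1$ and $b^--b_1$ are odd.

\begin{lemma}\label{lem:arith}
Suppose that $b^+-b_1$ and $b^--b_1$ are odd. Let $x\in L$ be primitive, with $x^2=0$.
\begin{enumerate}
\item There is an oriented plane field with $e(K)\cdot x=2$ and $e(\nu)\cdot x=0$.
\item If $b_2\ge3$, there are arbitrarily large primes $p$ for which there is an oriented plane field with $e(K)\cdot x=-2p$ and $e(\nu)\cdot x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=1$ in case (1) and $q=-p$ in case (2). For each sign, we need a characteristic element $c$ with $c\cdot x=2q$ and $c^2=m_\pm$.

Choose $y\in L$ with $x\cdot y=1$, so that $L=\langle x,y\rangle\oplus L'$ with $L'$ unimodular. Take any characteristic $c$. The number $c\cdot x$ is even, and by adding a multiple of $2y$ we arrange $c\cdot x=2q$. Adding $2x$ to $c$ now changes $c^2$ by $8q$ and leaves $c\cdot x$ fixed. As $c^2\equiv m_\pm\pmod 8$, this proves (1).

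For (2) it remains to arrange $c^2\equiv m_\pm\pmod p$. Since $L'\neq0$, there is $v\in L'$ with $v^2\ne0$. By Dirichlet's theorem, there are arbitrarily large primes $p$ which are congruent to $1$ modulo $8$ and modulo each non-zero member of $\{v^2,m_+,m_-\}$. By quadratic reciprocity, $m_\pm\equiv u^2v^2\pmod p$ for some integer $u$.

Write $c=\mu x+2qy+c'$ with $c'\in L'$. Then $c^2\equiv c'^2\pmod p$. As $p$ is odd, we can change $c'$ by an element of $2L'$ so that $c'\equiv uv\pmod p$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Clearly (1) implies (2), and we saw above that (2) implies (3). Assume (3). An indefinite unimodular lattice contains a non-zero element of square zero \cite{Serre}. Every non-zero rational class of square zero is a positive multiple of a primitive element $x\in L$.

Represent $x$ by a connected embedded surface $\Sigma$. Lemma \ref{lem:arith} (2) provides a plane field with $e(\nu)\cdot\Sigma=0$ and $e(K)\cdot\Sigma<\min\{\chi(\Sigma),0\}$. By Theorem B, the class $x$ contains a pre-symplectic structure of rank two, and so do its positive multiples.

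Finally, let $M$ be simply connected. A plane field forces $b^+$ and $b^-$ to be odd. If they are odd and $b_2\ne2$, then the form is indefinite and $b_2\ge4$.
\end{proof}

\subsection{Examples}

\begin{example}[The K3 surface]
Here $b^+=3$ and $b^-=19$. So every non-zero rational class of square zero on the K3 surface contains a nowhere vanishing closed $2$-form with $\eta\wedge\eta=0$. The same holds on every manifold homeomorphic to it.
\end{example}

\begin{example}[Products with a sphere]
Let $X$ be a closed connected almost complex manifold of dimension $2n$, and let $\sigma$ be the pullback to $S^2\times X$ of a compatible $2$-form. The factor $S^2$ is a formal sphere leaf for every class $a$ pulled back from $X$. By Theorem A, all these formal data are realizable, whether or not $X$ is symplectic. For instance, $S^2\times S^6$ carries an exact $2$-form of constant rank six.
\end{example}

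\begin{example}[Simply connected manifolds]
Let $M$ be simply connected, of dimension at least six. Suppose that $(2,0)$ lies in the image of $(e(K),c_1(\nu))\colon H_2(M;\ZZ)\to\ZZ^2$. By Remark \ref{rem:pi2} and Theorem A, the form $\sigma$ is homotopic to an exact pre-symplectic structure.
\end{example}

\section{\textsf{Obstructedness of the existence problem}}\label{sec:obs}

\subsection{Sphere leaves}

We use the following theorem; see also \cite{Candel}.

\begin{theorem}[Connes \cite{Connes}]\label{thm:Connes}
Consider an oriented foliation of a closed manifold by surfaces, with an invariant transverse measure. If the Euler class of the tangent bundle of the foliation is positive on the associated foliation cycle, then some leaf is a sphere.
\end{theorem}

\begin{proof}[End of the proof of Theorem A]
Let $\eta$ realize $(\sigma,a)$. Then $a^{n+1}=0$. The form $\eta^n$ defines an invariant transverse measure, and the value of $e(K)$ on its foliation cycle is $\bar\chi(\sigma,a)$. If this number is positive, Theorem \ref{thm:Connes} gives a leaf $\Sigma\cong S^2$.

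Orient $\Sigma$ by $K$, so that $e(K)\cdot\Sigma=2$. The form $\eta$ vanishes on $\Sigma$. The normal bundle $\nu|_\Sigma$ carries a flat symplectic connection, hence it is trivial as a symplectic bundle. So $\Sigma$ is a formal sphere leaf.
\end{proof}

\subsection{Dependence on the smooth structure}

In dimension four, a formal sphere leaf is an embedded sphere of square zero whose class is not torsion. On a manifold with $b^+>1$, such a sphere forces all Seiberg--Witten invariants to vanish \cite{FS}. On the other hand, a symplectic $4$-manifold with $b^+>1$ has a non-zero invariant \cite{Taubes}. Together with Theorems A and B, this gives the following dichotomy.

\begin{corollary}\label{cor:sign}
Let $M$ be a closed $4$-manifold which is aspherical, or symplectic with $b^+>1$.
\begin{enumerate}
\item Every pre-symplectic structure $\eta$ of rank two on $M$ satisfies $e(K)\cdot[\eta]\le0$.
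\item Let $\Sigma\subset M$ be a torus with $\Sigma\cdot\Sigma=e(\nu)\cdot\Sigma=0$ and $e(K)\cdot\Sigma\ne0$. Then $(\sigma,\PD[\Sigma])$ is realizable if, and only if, $e(K)\cdot\Sigma<0$.
\end{enumerate}
\end{corollary}

For instance, let $x$ be the class of a coordinate $2$-torus in $T^4$, and let $\sigma$ be given by Lemma \ref{lem:arith} (1). Then $(\sigma,-x)$ is realizable, while $(\sigma,x)$ is not.

\begin{proof}[Proof of Corollary D]
By Freedman's theorem \cite{Freedman}, the manifolds
$$M_1=3\,\CP^2\,\#\,21\,\overline{\CP}{}^2\qquad\text{and}\qquad M_2=\mathrm{K3}\,\#\,2\,\overline{\CP}{}^2$$
are homeomorphic. A summand $\CP^2\#\overline{\CP}{}^2$ of $M_1$ contains a sphere $\Sigma$ of square zero whose class is primitive. By Lemma \ref{lem:arith} (1), there is a plane field on $M_1$ with $e(K)\cdot\Sigma=2$ and $e(\nu)\cdot\Sigma=0$. For $a=\PD[\Sigma]$, the sphere $\Sigma$ is a formal sphere leaf. By Theorem A, these data are realizable.

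Transport the three classes to $M_2$ by an orientation preserving homeomorphism. By the theorem of Hirzebruch and Hopf, they again come from formal data. But $M_2$ is K\"ahler with $b^+=3$, and $e(K)\cdot a=2$. By Corollary \ref{cor:sign} (1), no pre-symplectic structure on $M_2$ has these classes.
\end{proof}

\appendix

\section{Reminder on convex integration}

Let $E\to W$ be a vector bundle. A subset $\mathcal R$ of the bundle of $1$-jets of sections is \emph{ample} if the following holds for every jet $j$ at a point $x$ and every covector $\xi\in T_x^*W$: each path component of the intersection of $\mathcal R$ with the affine space $j+\xi\otimes E_x$ has that whole space as its convex hull.

\begin{theorem}[Gromov \cite{Gromov}, see also \cite{EM}]\label{thm:Gromov}
Let $\mathcal R$ be open and ample. A section of $\mathcal R$ which is holonomic near a closed set is homotopic to a holonomic one, through sections of $\mathcal R$ and relative to a neighbourhood of that set.
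\end{theorem}

We apply it in two situations. Either $\dim W=2n+1$ and $\tau$ is the constant function $1$, or $\dim W=2n+2$ and $\tau$ is a nowhere vanishing $1$-form. A $2$-form $\phi$ is \emph{admissible} if $\phi^n\wedge\tau$ vanishes nowhere. The first case of the next statement is McDuff's theorem \cite{McDuff}, and the second follows from the same computation.

\begin{corollary}\label{cor:ample}
Let $\sigma$ be admissible and $\zeta$ closed, with $\sigma=\zeta$ near a closed set. There is a $1$-form $\beta$, vanishing near this set, such that $\zeta+d\beta$ is admissible. Moreover $\zeta+d\beta$ is homotopic to $\sigma$ through admissible forms, relative to a neighbourhood of the set.
\end{corollary}

\begin{proof}
Admissibility of $\zeta+d\beta$ is an open condition on the $1$-jet of $\beta$. The form $\sigma-\zeta$ lifts to a section of this relation which vanishes near the closed set. By Theorem \ref{thm:Gromov}, it suffices to check ampleness.

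For a $2$-form $\phi$ and covectors $\xi,b$ at a point, we have
$$(\phi+\xi\wedge b)^n\wedge\tau=\phi^n\wedge\tau+n\,\xi\wedge b\wedge\phi^{n-1}\wedge\tau .$$
This is an affine function of $b$, and it is constant if $\xi\wedge\tau=0$. Otherwise, consider the $2n$-dimensional space $\ker\xi$ in the first case, and $\ker\xi\cap\ker\tau$ in the second. The linear part has the same rank as the map $b\mapsto b\wedge\phi^{n-1}$ on this space. That rank is $2n$, $2$ or $0$, according as the rank of $\phi$ there is $2n$, $2n-2$ or smaller.

So the zero set of the affine function is empty, or everything, or an affine subspace of codimension at least two. Its complement is therefore empty, or connected with full convex hull.
\end{proof}

\end{document}
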